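# Trimmed barcodes and total persistence at the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sublevel sets of a continuous function on a closed manifold of dimension $n$ define a barcode; for a path, the bars are the branches of the associated real tree. If the function has $s$ derivatives, the $q$th powers of the lengths of the bars are known to be summable for $q>n/s$. We prove that they are still summable at $q=n/s$, in all homological degrees, when $1\le s\le n$. In particular, Lipschitz functions have finite total persistence of order $n$, and the Betti numbers of the level sets of a $C^n$ function are integrable. The result is false for $s<1$. The proof follows the length of the trimmed barcode along a multiscale approximation.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $n$, and let $f:M\to\mathbb R$ be continuous. When the level $y$ increases, homology classes of $\{f<y\}$ are created and destroyed, and the intervals during which they live form the barcode of $f$. We list the lengths of the finite bars, all degrees together, as $\ell_1(f)\ge\ell_2(f)\ge\cdots$, and put
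$$\|\ell(f)\|_q:=\Big(\sum_i\ell_i(f)^q\Big)^{1/q}.$$
The $q$th power of this quantity is the total persistence of order $q$. For $q=1$ it is essentially the integral over $y$ of the Betti numbers of $\{f<y\}$, which on the circle is the subject of Banach's indicatrix theorem [1].

The question of how much smoothness makes it finite goes back to Kronrod [17] and Vitushkin [24] for connected components, and to Yomdin [25] for the other Betti numbers. Cohen-Steiner, Edelsbrunner, Harer and Mileyko [10] proved that Lipschitz functions have finite total persistence of every order $q>n$. The best general result that we know is due to Buhovsky, Payette, I. Polterovich, L. Polterovich, Shelukhin and Stojisavljević [5]: if $s$ is an integer and $p>n/s$, then
$$\ell_N(f)\le C\|f\|_{W^{s,p}}\,N^{-s/n}.\tag{1.1}$$
Thus $\|\ell(f)\|_q$ is finite for $q>n/s$, and it can be infinite for $q<n/s$. At $q=n/s$, the bound (1.1) leads to a divergent series. It does not tell whether a Lipschitz function has finite total persistence of order $n$, nor whether the Betti numbers of the level sets of a $C^n$ function are integrable. To our knowledge, both questions were open for $n\ge3$. The second one has a positive answer on surfaces [17, 20, 22].

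For a path, these quantities have a geometric meaning which was worked out by Picard [19]. He associates a real tree to the path, trims a length $a$ off its branches, and reads the variation index of the path from the length $L^a$ of what remains. The branches are the bars, so, apart from the longest branch, $L^a=\sum_i(\ell_i-a)_+$. In higher dimension there is no tree for the intermediate degrees, but this trimmed length still makes sense. We use it to prove that
$$\|\ell(f)\|_{n/s}\le C\|f\|_{W^{s,p}}\qquad\text{for }1\le s\le n,\quad n/s<p\le\infty.\tag{1.2}$$
Here $s$ need not be an integer, and $W^{s,\infty}$ is the Hölder or Lipschitz class.

In Section 2, we recall the basic properties of barcodes and treat the two extreme degrees by means of the tree. We then estimate the variation of $L^a$ when the function is deformed and the trimming level $a$ is raised at the same time (Proposition 2.2). Only the values of the perturbation at critical points enter this estimate.

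In Section 3, we apply it to a sequence of spline approximations of $f$. This bounds the whole barcode by the corrections which are made on critical balls, that is, on the balls where an approximation has a critical point (Proposition 3.2).

The aim of Section 4 is to sum these corrections over all scales and to obtain (1.2). For integers $s<n$, we reach the optimal integrability condition $\nabla^sf\in L^{n/s,1}$ (Theorem 4.1). We deduce that
$$\int_{\mathbb R}b\big(f^{-1}(y)\big)\,dy\le C\|f\|_{W^{n,p}}\qquad(p>1)\tag{1.3}$$
for $C^n$ functions, where $b$ is the sum of the Betti numbers. So Betti numbers are integrable with exactly the number of derivatives required by the Morse–Sard theorem. We also give an application to Čech complexes, and we show that (1.2) fails for $s<1$.

The Appendix contains the proofs of two approximation lemmas.

**Remark 1.1.** Several ingredients come from earlier work. The use of local polynomial approximation together with bounds from real algebraic geometry is the method of [25, 5]. Following critical values along a deformation is the idea of the vineyards of [11], and it is used in [23] for Wasserstein stability. The link between Picard's tree and barcodes is developed by Perez [18], who also studies Hölder functions above the critical exponent. The maximal function of Section 4.1 is of the type introduced in [6]. What we add is the bound by critical balls and the summation of these balls over scales.

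**Remark 1.2.** For $s=n\ge3$, our proof needs $\nabla^nf\in L\log L$. We do not know whether $L^1$ is enough, as it is for the Morse–Sard property [4]. We do not treat the range $s>n$, where the critical exponent is less than 1, nor the vector-valued setting of [5].

**Remark 1.3.** Constants $C$ and $c$ are positive, may vary from one occurrence to the next, and never depend on $f$. The average of $g$ on a set $E$ is written $\langle g\rangle_E$. On any measure space $(X,\mu)$, we use the Lorentz norm
$$\|g\|_{q,1}:=\int_0^\infty\mu\{|g|>\lambda\}^{1/q}\,d\lambda ,$$
which is the $L^1$ norm when $q=1$.

## 2. Functions and barcodes

We assume that $M$ is connected and take homology with coefficients in a fixed field. By the Nash–Tognoli theorem [3, Chapter 14], we may suppose that $M$ is a nonsingular compact algebraic subset of some $\mathbb R^D$. The choice of the metric only affects constants.

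### 2.1. Basic definitions and properties

We need three standard facts; see [7, 8, 21].

1. Every continuous $f$ has a barcode. It contains $b(M)$ infinite bars, all finite endpoints lie in $[\min f,\max f]$, and only finitely many bars are longer than a given $a>0$.
2. In each degree, the bars of $f$ and $g$ can be matched so that endpoints move by at most $\|f-g\|_\infty$, the unmatched bars having length at most $2\|f-g\|_\infty$.
3. If $f$ is a $C^2$ Morse function, the finite endpoints of its bars are its critical values, and each critical point is used exactly once.

We complete the sequence $\ell_i(f)$ by zeros when it is finite. The second fact gives
$$|\ell_i(f)-\ell_i(g)|\le2\|f-g\|_\infty ,\tag{2.1}$$
also degree by degree. In particular $\|\ell(f)\|_q$ is lower semicontinuous for uniform convergence.

For $a\ge0$, the trimmed length is
$$L^a(f):=\sum_i(\ell_i(f)-a)_+ .$$
It determines the total length of the $N$ longest bars:
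$$S_N(f):=\sum_{i\le N}\ell_i(f)=\min_{a\ge0}\big(L^a(f)+Na\big).\tag{2.2}$$
Indeed $L^a\ge S_N-Na$ for all $a$, with equality at $a=\ell_N$.

### 2.2. The tree in the extreme degrees

The connected components of the sublevel sets of $f$ form a tree, which in dimension one is the tree associated to $-f$ in [19]. Distinct branches correspond to disjoint parts of $M$, and this is enough to bound their lengths.

**Proposition 2.1.** *Let $f$ be smooth. Its finite bars $I$ of degrees $0$ and $n-1$ satisfy*
$$\Big(\sum_I|I|^n\Big)^{1/n}\le C\|\nabla f\|_{n,1}.$$

*Proof.* By lower semicontinuity, we can suppose that $f$ is a Morse function with distinct critical values. A finite bar $I=[u,v)$ of degree 0 corresponds to a local minimum $x_I$ with $f(x_I)=u$, and $v$ is the lowest level at which $x_I$ is connected to a lower minimum. Let $\phi_I(x)$ be the infimum, over paths from $x_I$ to $x$, of the maximum of $f$ on the path.

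The function $\phi_I$ is Lipschitz, satisfies $\phi_I\ge f$, and is locally constant on $\{\phi_I>f\}$. Hence $\min(\phi_I,v)$, which has oscillation $|I|$, has gradient $\nabla f\,1_{U_I}$ almost everywhere, where
$$U_I:=\{\phi_I=f<v\}.$$
The sets $U_I$ are disjoint. Indeed, a common point would connect two minima below the upper endpoints of both bars, which is impossible for the higher of the two minima.

The Sobolev inequality $\operatorname{osc}g\le C\|\nabla g\|_{n,1}$ gives
$$|I|\le C\int_0^\infty\operatorname{vol}\big(U_I\cap\{|\nabla f|>\lambda\}\big)^{1/n}\,d\lambda .$$
We take the $\ell^n$ norm in $I$ and apply Minkowski's inequality. This proves the result in degree 0.

If $M$ is orientable over the field, the finite bars of $f$ in degree $n-1$ have the same lengths as those of $-f$ in degree 0, by duality [9]. Otherwise the characteristic is not 2. The transfer map then shows that the barcode of $f$ is contained in the barcode of its lift to the orientation cover. ∎

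### 2.3. Trimming along a deformation

In the other degrees, we cannot assign a region of $M$ to each bar. We study instead how the trimmed length is built up. For $\xi\in\mathbb R^D$, we write $\xi\cdot x$ for the corresponding linear function on $M$.

**Proposition 2.2.** *Let $g,h\in C^2(M)$, let $g_t=g+th$, and let $\mathcal B$ be a finite cover of $M$ by closed sets. Suppose that for all $t\in[0,1]$ and $\xi\in\mathbb R^D$, the function $g_t+\xi\cdot x$ has at most $\nu$ nondegenerate critical points in each $B\in\mathcal B$. Let $\mathcal C$ be the family of those $B\in\mathcal B$ which contain a critical point of $g_t$ for some $t\in[0,1]$. Then each $g_t$ has at most $\nu\,\#\mathcal B$ finite bars, and for $a,\varepsilon\ge0$,*
$$L^{a+2\varepsilon}(g_1)\le L^a(g_0)+\nu\sum_{B\in\mathcal C}\Big(\sup_B|h|-\varepsilon\Big)_+ .\tag{2.3}$$

*Proof.* We first reduce the problem to Morse functions, then differentiate in $t$.

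*Step 1.* For fixed $t$, Sard's theorem shows that $g_t+\xi\cdot x$ is a Morse function for almost every $\xi$. It then has at most $\nu\,\#\mathcal B$ finite bars. By (2.1), this bound holds for all $(t,\xi)$, so $L^a(g_t+\xi\cdot x)$ is a Lipschitz function of $(a,t,\xi)$.

By Fubini's theorem, there are arbitrarily small $\xi$ such that $g_t+\xi\cdot x$ is a Morse function for almost every $t$. By compactness, if $\xi$ is small, none of these functions has a critical point in a set of $\mathcal B\setminus\mathcal C$. It is enough to prove (2.3) for $g+\xi\cdot x$, with the same family $\mathcal C$, and to let $\xi$ tend to 0. We therefore suppose that $g_t$ is a Morse function for almost every $t$.

*Step 2.* Put $\varphi(t)=L^{a+2\varepsilon t}(g_t)$. Consider $t<1$ such that $g_t$ is a Morse function and $\varphi'(t)$ exists, and let $x_i$ be the critical points of $g_t$. For $t'$ close to $t$, the function $g_{t'}$ is a Morse function, with critical values
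$$y_i(t')=y_i(t)+(t'-t)h(x_i)+o(t'-t).$$
Choose a sequence $t'\downarrow t$ along which the finite bars of $g_{t'}$ are the intervals $[y_i(t'),y_l(t'))$ for one fixed family $\Pi$ of disjoint pairs $(i,l)$. By (2.1), the lengths of the finite bars of $g_t$ are the nonzero numbers among $y_l(t)-y_i(t)$, for $(i,l)\in\Pi$. Since $u_+-v_+\le(u-v)_+$, we obtain
$$\varphi'(t)\le\sum_{(i,l)\in\Pi}\big(h(x_l)-h(x_i)-2\varepsilon\big)_+\le\sum_i\big(|h(x_i)|-\varepsilon\big)_+ .$$
Each $x_i$ lies in a set of $\mathcal C$, and each such set contains at most $\nu$ of these points. We conclude by integrating in $t$. ∎

## 3. Barcodes and multiscale approximation

### 3.1. Splines on the manifold

Choose a finite cover of $M$ by open sets $U_\alpha$ and linear maps $\pi_\alpha:\mathbb R^D\to\mathbb R^n$, such that $\pi_\alpha$ is a chart on a neighbourhood of $\overline U_\alpha$ and $\pi_\alpha(U_\alpha)$ is a ball. Let $(\chi_\alpha)$ be a smooth partition of unity, with $\chi_\alpha$ compactly supported in $U_\alpha$.

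On $\mathbb R^n$, we use a spline quasi-interpolant (see for instance [12])
$$Q_ru(z)=\sum_{i\in\mathbb Z^n}\Big(\int u\big(r(i+w)\big)\psi(w)\,dw\Big)\,\Phi(z/r-i).$$
Here $\Phi$ is the tensor product B-spline of degree $n+3$ in each variable. It is compactly supported, of class $C^3$, and polynomial on each cube of the unit grid. The function $\psi$ is bounded and compactly supported, and it is chosen so that $Q_r$ reproduces the polynomials of degree at most $n+3$.

Let $r_j=2^{-j}$. For a function $u$ on $M$ and for large $j$, define
$$u_\alpha:=(\chi_\alpha u)\circ\pi_\alpha^{-1},\qquad A_ju:=\sum_\alpha(Q_{r_j}u_\alpha)\circ\pi_\alpha .\tag{3.1}$$
The term of index $\alpha$ is compactly supported in $U_\alpha$ and is extended by 0.

Let $\mathcal B_j$ be the family of closed balls of radius $r_j$ centred at the points of a maximal $r_j$-separated subset of $M$. For $B\in\mathcal B_j$, let $B^*$ be the concentric ball of radius $Kr_j$. For fixed $K$, the balls $B^*$ of one generation have bounded overlap and volume comparable to $r_j^n$.

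**Lemma 3.1.** *One can choose $K$, $j_0$ and $\nu$ so that the following holds for $j\ge j_0$, for $B\in\mathcal B_j$, and for every convex combination $A$ of $A_j$ and $A_{j+1}$.*

1. *For all $u$ and $\xi$, the function $Au+\xi\cdot x$ has at most $\nu$ nondegenerate critical points in $B$.*
2. *On $B$, the function $Au$ depends only on the restriction of $u$ to $B^*$, and $|Au|+r_j|\nabla Au|\le C\langle|u|\rangle_{B^*}$.*
3. *On $B$, for $1\le l\le n+1$, one has $|Au-u|+r_j|\nabla(Au-u)|\le Cr_j^l\|u\|_{C^l(B^*)}$.*

The proof is given in Appendix A.1.

### 3.2. The critical balls

Let $f$ be smooth and put $f_j=A_jf$, so that $f_j$ converges uniformly to $f$. We say that $B\in\mathcal B_j$ is *critical* if some convex combination of $f_j$ and $f_{j+1}$ has a critical point in $B$. Let $\mathcal C_j$ be the family of these balls, and let $\mathcal C$ be the disjoint union of the $\mathcal C_j$ for $j\ge j_0$. Given $s$, define for $B\in\mathcal B_j$
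$$c_B:=\sup_B|f_{j+1}-f_j|,\qquad\gamma_B:=r_j^{-s}c_B .$$
We endow $\mathcal C$ with the measure $\mu$ which gives mass $r_j^n$ to each ball of $\mathcal C_j$.

**Proposition 3.2.** *Let $0<s\le n$ and $q=n/s$. Then*
$$\|\ell(f)\|_q\le C\|f\|_{L^1}+C\|\gamma\|_{q,1},$$
*where the last norm is taken on $(\mathcal C,\mu)$.*

*Proof.* Let $c_j(1)\ge c_j(2)\ge\cdots$ be the numbers $c_B$ for $B\in\mathcal C_j$, completed by zeros. Fix $N$, and apply Proposition 2.2 to $g=f_j$ and $h=f_{j+1}-f_j$, with $\varepsilon=c_j(N)$. This gives
$$L^{a+2\varepsilon}(f_{j+1})+N(a+2\varepsilon)\le L^a(f_j)+Na+2N\varepsilon+\nu\sum_{i\le N}c_j(i).$$
Minimizing in $a$ and using (2.2), we get
$$S_N(f_{j+1})\le S_N(f_j)+(\nu+2)\sum_{i\le N}c_j(i).$$
We sum over $j$. Since $S_N$ is continuous for uniform convergence,
$$\sum_{i\le N}\ell_i(f)\le\sum_{i\le N}\Big(\ell_i(f_{j_0})+(\nu+2)\sum_jc_j(i)\Big)\qquad\text{for all }N .$$
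Both sequences are nonincreasing in $i$, and $q\ge1$. The Hardy–Littlewood–Pólya majorization inequality therefore yields
$$\|\ell(f)\|_q\le\|\ell(f_{j_0})\|_q+C\Big\|\sum_jc_j(\cdot)\Big\|_{\ell^q}.\tag{3.2}$$
The function $f_{j_0}$ has a bounded number of finite bars, and their lengths are at most $2\|f_{j_0}\|_\infty\le C\|f\|_{L^1}$. This bounds the first term.

For the second term, let $n_j(\lambda)$ be the number of $B\in\mathcal C_j$ with $\gamma_B>\lambda$. Then
$$\sum_jc_j(i)=\int_0^\infty\sum_jr_j^s\,1_{\{i\le n_j(\lambda)\}}\,d\lambda .$$
A sum of distinct terms $r_j^s$ is at most a constant times its largest term, and $sq=n$. Hence
$$\sum_i\Big(\sum_jr_j^s1_{\{i\le n_j(\lambda)\}}\Big)^q\le C\sum_jr_j^n\,n_j(\lambda)=C\mu\{\gamma>\lambda\}.$$
Minkowski's inequality now bounds the last term of (3.2) by $C\|\gamma\|_{q,1}$. ∎

## 4. The critical exponent

For noninteger $s$, we denote by $W^{s,p}$ the Sobolev–Slobodeckij space, which is the Hölder space when $p=\infty$.

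**Theorem 4.1.** *Let $1\le s\le n$ and $q=n/s$, and let $f$ be continuous on $M$.*

1. *If $q<p\le\infty$, then $\|\ell(f)\|_q\le C\|f\|_{W^{s,p}}$.*
2. *If $s$ is an integer and $F=\sum_{l\le s}|\nabla^lf|$, then $\|\ell(f)\|_q\le C\|F\|_{q,1}$ for $s<n$, and $\|\ell(f)\|_1\le C\|F\|_{L\log L}$ for $s=n$.*

Mollification in charts gives smooth functions which converge uniformly to $f$, and whose norms are at most a constant times that of $f$. By lower semicontinuity, we may thus assume that $f$ is smooth. For integer $s$, the first statement follows from the second one, because $M$ has finite volume. We consider separately $s>1$ and $s=1$.

### 4.1. Smoothness greater than one

Let $m\ge1$ be the largest integer such that $m<s$. Fix a small $\rho_0$. For each $x\in M$, select measurably one of the charts, in such a way that it contains the coordinate ball $D(x,\rho_0)$. Derivatives $D^l$ and balls $D(x,\rho)$ refer to this chart. Let $T_x$ be the Taylor polynomial of $f$ of degree $m$ at $x$, and put
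$$G(x):=\sum_{l\le m}|D^lf(x)|+\sup_{\rho\le\rho_0}\rho^{1-s}\big\langle|D(f-T_x)|\big\rangle_{D(x,\rho)} .$$

**Lemma 4.2.** *For $\rho\le\rho_0$, one has $\langle|f-T_x|\rangle_{D(x,\rho)}\le C\rho^sG(x)$. Moreover, $\|G\|_{q,1}$ is bounded by a constant times each of the right-hand sides of Theorem 4.1.*

This is proved in Appendix A.2. In view of Proposition 3.2 and of $|f|\le G$, the case $s>1$ of the theorem follows from the next result.

**Proposition 4.3.** *If $1<s\le n$, then $\|\gamma\|_{q,1}\le C\|G\|_{q,1}$.*

*Proof.* We take $j_0$ large enough for the following to hold: if $B\in\mathcal B_j$ and $x\in B^*$, then $B^*\subset D(x,Cr_j)$, with $Cr_j\le\rho_0$. For such a ball we write
$$r=r_j,\qquad G_B=\inf_{B^*}G,\qquad w_B=\langle|\nabla f|\rangle_{B^*}.$$

*Step 1: the size of a correction.* Let $x\in B^*$ and let $A$ be a convex combination of $A_j$ and $A_{j+1}$. Write
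$$Af-T_x=A(f-T_x)+(AT_x-T_x).$$
The derivatives of $T_x$ are bounded by $CG(x)$ on $B^*$. Lemma 4.2 and Lemma 3.1, used with $l=m+2\ge s+1$, give
$$|Af-T_x|+r|\nabla(Af-T_x)|\le Cr^sG(x)\qquad\text{on }B.\tag{4.1}$$
In particular $\gamma_B\le CG_B$. If we repeat the argument with the constant $\langle f\rangle_{B^*}$ in place of $T_x$ and use Poincaré's inequality, we find $c_B\le Crw_B+Cr^{s+1}\langle G\rangle_{B^*}$. Therefore
$$\gamma_B\le C\min\big(G_B,\ r^{1-s}w_B\big)+Cr\langle G\rangle_{B^*}.\tag{4.2}$$

*Step 2: sharing the correction among the points of $B^*$.* Define
$$\omega_x(r):=\sum_{2\le l\le m}|D^lf(x)|\,r^{l-1}+G(x)\,r^{s-1},\qquad\theta_j(x):=\frac{|\nabla f(x)|}{\omega_x(r_j)} .$$
If $G(x)=0$, then $\nabla f(x)=0$ and we put $\theta_j(x)=0$.

For $x\in B^*$, the definition of $G$ shows that $\langle|DT_x|\rangle_{B^*}\le C(w_B+r^{s-1}G(x))$. In the chart of $x$, the set $B^*$ contains a ball of radius $cr$ lying within distance $Cr$ of $x$. By equivalence of norms on polynomials of bounded degree, we deduce
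$$\omega_x(r)\le C\big(w_B+r^{s-1}G(x)\big).$$
Since $t\mapsto t/(w_B+r^{s-1}t)$ is nondecreasing,
$$G(x)\theta_j(x)\ge c\,|\nabla f(x)|\,\frac{G_B}{w_B+r^{s-1}G_B}.$$
Averaging on $B^*$ gives $\langle G\theta_j\rangle_{B^*}\ge c\min(G_B,r^{1-s}w_B)$; this inequality is trivial if $G_B$ or $w_B$ vanishes. With (4.2), we obtain
$$\gamma_B\le C\big\langle G\,(\theta_j+r_j)\big\rangle_{B^*}.\tag{4.3}$$

*Step 3: summation over the critical balls.* Suppose that $B\in\mathcal C_j$, so that $\nabla Af(z)=0$ for some $A$ and some $z\in B$. For $x\in B^*$, the estimate (4.1) gives $|DT_x(z)|\le Cr^{s-1}G(x)$. On the other hand $DT_x(x)=Df(x)$, and
$$|DT_x(z)-DT_x(x)|\le C\sum_{2\le l\le m}|D^lf(x)|\,r^{l-1}.$$
Thus there is a constant $C_0$ such that
$$\theta_j\le C_0\quad\text{on }B^*,\qquad\text{for every }B\in\mathcal C_j .\tag{4.4}$$

All the powers of $r$ in $\omega_x(r)$ are at least $\kappa=\min(1,s-1)$, which is positive. So $\theta_{j+1}\ge2^\kappa\theta_j$, and at each point
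$$\sum_j\theta_j\,1_{\{\theta_j\le C_0\}}\le C.\tag{4.5}$$

With the functions $\theta_j$ kept fixed, consider the linear operator
$$(Rg)_B:=\big\langle g\,(\theta_j+r_j)\big\rangle_{B^*},\qquad B\in\mathcal C_j .$$
By (4.4), it is bounded from $L^\infty(M)$ to $L^\infty(\mu)$. By (4.4), (4.5) and the bounded overlap in each generation, it is bounded from $L^1(M)$ to $L^1(\mu)$. By interpolation [2], it is bounded from $L^{q,1}(M)$ to $L^{q,1}(\mu)$. The proposition follows, since $\gamma\le C\,RG$ by (4.3). ∎

### 4.2. Smoothness one

When $s=1$, the exponent $\kappa$ vanishes and (4.5) is lost. If $n\le2$, all the finite bars have degree 0 or $n-1$, so the theorem follows from Proposition 2.1. If $n\ge3$, we use the orthogonality between scales, which is sufficient because the critical exponent $n$ is larger than 2.

**Proposition 4.4.** *If $s=1$ and $n\ge3$, then $\|\gamma\|_{n,1}\le C\|F\|_{n,1}$.*

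*Proof.* For a function $u$ on $\mathbb R^n$, put
$$e_u(z,\rho):=\rho^{-1}\inf_{P\text{ affine}}\langle|u-P|\rangle_{D(z,\rho)},$$
and endow $\mathbb R^n\times(0,\infty)$ with the measure $\sigma=dz\,d\rho/\rho$. Dorronsoro's theorem [14] gives $\|e_u\|_{L^2(\sigma)}\le C\|\nabla u\|_{L^2}$, and clearly $e_u\le C\|\nabla u\|_\infty$.

The map $u\mapsto e_u$ is sublinear. By the theorem of DeVore and Scherer [13], the real interpolation space $(W^{1,2},W^{1,\infty})_{1-2/n,\,1}$ consists of the functions such that $u$ and $\nabla u$ are in $L^{n,1}$. Consequently
$$\|e_u\|_{n,1}\le C\big(\|u\|_{n,1}+\|\nabla u\|_{n,1}\big).\tag{4.6}$$

Now consider the term of index $\alpha$ in $f_{j+1}-f_j$, as given by (3.1), and a ball $B\in\mathcal B_j$ on which it does not vanish identically. The operators $Q_{r_j}$ and $Q_{r_{j+1}}$ are local and reproduce affine functions. Hence, for some constant $K'$, this term is bounded on $B$ by $Cr_j\,e_{f_\alpha}(z,\rho)$, for every $(z,\rho)$ in the box
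$$\pi_\alpha(B)\times[K'r_j,2K'r_j].$$
Here $f_\alpha=(\chi_\alpha f)\circ\pi_\alpha^{-1}$. For each $\alpha$, these boxes have $\sigma$-measure comparable to $r_j^n$, and they have bounded overlap as $j$ and $B$ vary. Thus
$$\mu\{\gamma>\lambda\}\le C\sum_\alpha\sigma\{e_{f_\alpha}>c\lambda\},$$
and we conclude by (4.6). ∎

Together with Proposition 3.2, this completes the proof of Theorem 4.1.

### 4.3. Level sets and Čech complexes

**Corollary 4.5.** *If $f$ is of class $C^n$, then (1.3) holds for every $p>1$. In particular,*
$$\int_{\mathbb R}b\big(f^{-1}(y)\big)\,dy\le C\big(\|f\|_{L^2}+\|\Delta^{n/2}f\|_{L^2}\big).$$

*Proof.* By the Morse–Sard theorem, almost every $y$ is a regular value. The sublevel sets do not change homotopy type near such a value, so $b(\{f\le y\})$ is the number of bars containing $y$. Hence
$$\int_{\min f}^{\max f}b(\{f\le y\})\,dy\le\|\ell(f)\|_1+b(M)\operatorname{osc}f ,$$
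and the same holds for $-f$. The Mayer–Vietoris sequence gives
$$b(f^{-1}(y))\le b(\{f\le y\})+b(\{f\ge y\})+b(M).$$
We apply Theorem 4.1 with $s=n$, together with $\operatorname{osc}f\le C\|f\|_{W^{n,p}}$. The last statement is the case $p=2$. ∎

For $n=2$, the last inequality is that of Polterovich and Sodin [22]. In higher dimension, the results of [5] require more than $n$ derivatives.

**Corollary 4.6.** *There is a constant $C_n$ with the following properties.*

1. *Every $1$-Lipschitz function on $[0,1]^n$ satisfies $\sum_i\ell_i^n\le C_n$.*
2. *If $X\subset\mathbb R^n$ is compact and has diameter at most $1$, the finite bars of the distance function $d_X$ satisfy $\sum_i\ell_i^n\le C_n$.*

*Proof.* For the first statement, subtract a constant so that $f$ vanishes somewhere. The folding map $\Psi$ from the torus $\mathbb R^n/2\mathbb Z^n$ onto the cube is a Lipschitz retraction. So the persistent homology of $f$ is a direct summand of that of $f\circ\Psi$, to which Theorem 4.1 applies with $s=1$.

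For the second statement, place $X$ in $\mathbb R^n/10\mathbb Z^n$ and let $f=\min(d_X,2)$. For $y\le2$, the set $\{f<y\}$ is a copy of the subset $\{d_X<y\}$ of $\mathbb R^n$, and the latter is star-shaped for $y>1$. Thus the finite bars of $d_X$ are bars of $f$. ∎

When $X$ is finite, the barcode of $d_X$ is its Čech barcode. In degree 0, the second statement is the classical bound on the $n$th powers of the edges of a minimal spanning tree (see [15] for the plane). The corollary extends it to all degrees, uniformly in the number of points.

### 4.4. Optimality

We use the following observation. Suppose that there are $N\ge2$ disjoint open sets such that, for each of them, the minimum of $f$ on the boundary exceeds its infimum inside by more than $a$. Then
$$\ell_{N-1}(f)\ge a.\tag{4.7}$$
For Morse functions with distinct critical values, this follows from the description of the bars of degree 0 in Section 2.2. The general case follows by (2.1).

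**Proposition 4.7.**

1. *If $s>0$ and $q<n/s$, there is $f\in W^{s,\infty}(M)$ with $\|\ell(f)\|_q=\infty$.*
2. *If $0<s<1$, there is $f\in W^{s,\infty}(\mathbb R^n/\mathbb Z^n)$ with $\|\ell(f)\|_{n/s}=\infty$.*

*Proof.* For the first statement, take disjoint balls $D_1,D_2,\dots$ in a chart and a smooth bump $\chi$ of height 1. In $D_i$, place $N_i\ge c_i\rho_i^{-n}$ disjointly supported translates of $-\rho_i^s\chi(\cdot/\rho_i)$, where $c_i$ depends only on $D_i$. The sum $f$ of all these bumps is in $W^{s,\infty}$. By (4.7),
$$\|\ell(f)\|_q^q\ge(N_i-1)(\rho_i^s/2)^q ,$$
and this tends to infinity if $\rho_i$ decreases fast enough.

For the second statement, let $\phi(x)=\sum_i\cos2\pi x_i$, let $\rho_j=R^{-j}$ for a large integer $R$, and put
$$f(x)=\sum_{j\ge1}\rho_j^s\,\phi(x/\rho_j).$$
This Weierstrass function is Hölder continuous of order $s$. Consider a cube of the grid of mesh $\rho_j$. On its boundary, the $j$th term exceeds its value at the centre by at least $2\rho_j^s$. The other terms together oscillate on the cube by at most $C(R^{s-1}+R^{-s})\rho_j^s$, which is less than $\rho_j^s$ for large $R$. By (4.7), $\ell_N(f)\ge\rho_j^s$ for $N<\rho_j^{-n}$. Hence $\ell_N(f)\ge cN^{-s/n}$ for all $N$. ∎

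**Remark 4.8.** For integers $s<n$, the space $L^{n/s,1}$ in Theorem 4.1 cannot be replaced by a larger rearrangement invariant space. Indeed, let $u$ be smooth and supported in a small ball, and let $f$ consist of two disjoint copies of $u$. By (4.7), $\|u\|_\infty\le\max(\ell_1(f),\ell_1(-f))$. So any norm which controls the barcode controls the supremum norm, and $L^{n/s,1}$ is optimal for that embedding [16].

## Appendix

### A.1. Proof of Lemma 3.1

The term of index $\alpha$ in $Au$ is supported within distance $Cr_j$ of the support of $\chi_\alpha$, and its value at a point depends only on the values of $u$ within distance $Cr_j$ of that point. We choose $K$ large, and then $j_0$ large. For each $\alpha$, either this term and $\chi_\alpha$ both vanish on the doubled ball $2B$, or $B^*\subset U_\alpha$. In the latter case, $\pi_\alpha(B^*)$ contains a Euclidean ball which covers $\pi_\alpha(B)$ and all the points used to compute the term on $B$.

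The second property follows from the formula for $Q_r$. For the third one, write
$$Au-u=\sum_\alpha\big(Qu_\alpha-u_\alpha\big)\circ\pi_\alpha ,$$
where $Q$ is a convex combination of $Q_{r_j}$ and $Q_{r_{j+1}}$. Subtract from $u_\alpha$ its Taylor polynomial of degree $l-1$ at the centre of $\pi_\alpha(B)$, which is reproduced by $Q$, and estimate the remainder as in the second property.

Let us prove the first property. Remove from the interior of $2B$ the inverse images, under the relevant $\pi_\alpha$, of the hyperplanes of the grid of mesh $r_{j+1}$. What remains is dense, and it is the union of a bounded number of open sets, indexed by the grid cells which contain the points $\pi_\alpha(x)$. Since the maps $\pi_\alpha$ are linear, $g=Au+\xi\cdot x$ coincides on each of these sets with a polynomial on $\mathbb R^D$ of degree at most $n(n+3)$.

The function $g$ is of class $C^2$, so at every point of $B$ it has the same 2-jet as the restriction to $M$ of one of these polynomials. A nondegenerate critical point of $g$ is thus an isolated critical point of such a restriction. The critical sets on $M$ of polynomials of bounded degree form a semialgebraic family, so their number of connected components is uniformly bounded [3, Chapter 9]. This gives $\nu$. ∎

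### A.2. Proof of Lemma 4.2

Let $v$ be smooth, let $l\ge0$, and suppose that the derivatives of $v$ of order less than $l$ vanish at $x$. Taylor's formula along the rays from $x$ gives
$$\langle|v|\rangle_{D(x,\rho)}\le C\rho^l\sup_{\rho'\le\rho}\langle|D^lv|\rangle_{D(x,\rho')}.\tag{A.1}$$
With $v=f-T_x$ and $l=1$, this is the first statement of the lemma. For the second statement we take $v=D(f-T_x)$.

If $s$ is an integer, we use $l=m=s-1$. Then $D^lv=D^sf$, so $G\le C\,\mathcal MF$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. This operator is bounded on $L^{q,1}$ for $q>1$, and from $L\log L$ to $L^1$ [2].

If $s$ is not an integer, we use $l=m-1$, so that $D^lv=D^mf-D^mf(x)$. Put
$$H(x):=\Big(\int_{D(x,\rho_0)}\frac{|D^mf(z)-D^mf(x)|^p}{|z-x|^{n+(s-m)p}}\,dz\Big)^{1/p},$$
with the usual supremum if $p=\infty$. By Hölder's inequality, $\langle|D^lv|\rangle_{D(x,\rho')}\le C\rho'^{\,s-m}H(x)$. Thus
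$$G\le\sum_{l\le m}|D^lf|+CH .$$
Since $p>q$ and $M$ has finite volume, $\|G\|_{q,1}\le C\|G\|_{L^p}\le C\|f\|_{W^{s,p}}$. ∎
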